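# Countable Lebesgue spectrum for time changes of Heisenberg nilflows and of linear flows on the three-torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** For almost every Heisenberg nilflow, every real-analytic time change is either smoothly trivial or has countable Lebesgue spectrum. The same holds for the smooth time changes studied by Avila, Forni and Ulcigrai, which proves their spectral conjecture for almost every frequency. We also show that Fayad's analytic reparametrizations of linear flows on $\mathbb T^3$ have countable Lebesgue spectrum. Three is the lowest possible dimension; the previous record was five. Both results rest on an $L^1$ version of the thin flow-box criterion of Fayad, Forni and Kanigowski.

## 1. Introduction

A flow has *countable Lebesgue spectrum* if its Koopman group on mean-zero functions is unitarily equivalent to a countably infinite sum of copies of the regular representation of $\mathbb R$. We write $\mathbb T=\mathbb R/\mathbb Z$ and $e(t)=e^{2\pi it}$, and $\mu$ denotes Haar measure on a torus.

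### 1.1. Heisenberg nilflows

A minimal nilflow $\phi_t$ on a three-dimensional Heisenberg nilmanifold has a global section $\mathbb T^2$ with constant return time $t_0$. The return map is
$$S(x,y)=(x+\alpha,\ y+Ex+\beta),\tag{1}$$
where $E\ge1$ is an integer and the irrational number $\alpha$ is the slope of the toral factor [AFU, Lemma 1]. Let $W$ generate the nilflow and let $F>0$ be smooth. The time change generated by $W/F$ is the special flow over $S$ with roof $f=\int_0^{t_0}F\circ\phi_t\,dt$. This roof is real analytic if $F$ is.

We call $f$ *trivial* if $f=c+u\circ S-u$ with $c$ constant and $u$ smooth. The time change is then smoothly conjugate to the nilflow run at constant speed.

**Previous results.** Avila, Forni and Ulcigrai [AFU] proved mixing for the non-trivial roofs in a dense class consisting of trigonometric polynomials in $y$. They conjectured that these flows have countable Lebesgue spectrum (see their introduction and Question (e)). Mixing was extended to general nilflows in [AFRU].

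For generic time changes, Forni and Kanigowski [FK1] proved stretched polynomial decay of correlations for almost every $\alpha$, and polynomial decay for $\alpha$ of bounded type. They explain that the square-integrability method of [FU, FFK] fails here, because the shear is only of order $\sqrt t$. Even for bounded type, the existence of an absolutely continuous spectral component was left open in [FK2]. I know of no later result on this question.

**New result.** Let $q_i$ be the continued fraction denominators of $\alpha$. Write $\alpha\in\mathcal L$ if there is $c_\alpha>0$ such that, for all $0<s<s'$,
$$\#\{i: N^s\le q_i\le N^{s'}\}\ge c_\alpha(s'-s)\log N\quad\text{for all large }N.\tag{2}$$
By Lévy's theorem, $i^{-1}\log q_i$ has a finite positive limit for almost every $\alpha$. Hence $\mathcal L$ has full measure. It also contains every number of bounded type.

**Theorem A.** *There is a dense $G_\delta$ set $\mathcal Q\subset C^\infty(\mathbb T^2,\mathbb R)$, containing all real-analytic functions and all smooth functions that are trigonometric polynomials in $y$, such that the following holds for every map (1) with $\alpha\in\mathcal L$.*

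1. *If $f\in\mathcal Q$ is positive and non-trivial, the special flow with roof $f$ has countable Lebesgue spectrum.*
2. *For every $\tilde f\in C^\infty(\mathbb T^2,\mathbb R)$, and almost every $t$ for which $f=\tilde f+t\cos2\pi y$ is positive, the special flow with roof $f$ has countable Lebesgue spectrum.*

For example, part 1 applies to $f=2+\sin 2\pi y$. The theorem does not cover the null set of frequencies outside $\mathcal L$. For $\alpha\in\mathcal L$, the smooth roofs it leaves undecided form a meagre set that has measure zero on every line in the direction $\cos2\pi y$.

### 1.2. Linear flows on tori

Kolmogorov's 1954 ICM address raised the problem of the spectra of analytic time changes of linear flows. On $\mathbb T^2$ the spectrum is always singular [K1]. Fayad [F1] constructed mixing examples on $\mathbb T^3$, whose spectral type remained undetermined (see [F2]). Abdedou, Fayad and Kessi [AFK] obtained countable Lebesgue spectrum on $\mathbb T^5$ and left $\mathbb T^3$ and $\mathbb T^4$ open.

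**Theorem B.** *For every $d\ge3$, some real-analytic time change of a minimal linear flow on $\mathbb T^d$ has countable Lebesgue spectrum. For $d=3$ one can take Fayad's flows, recalled in Section 6.*

### 1.3. Method

Fayad, Forni and Kanigowski [FFK], building on [FU], obtain infinite multiplicity from observables with orthogonal transverse profiles on a thin flow box. Their correlations are known exactly until the box returns, and shear controls the later times.

We use this idea with spectral densities estimated in $L^1$ instead of $L^2$. At time scale $N$ we may then discard a set of measure $N^{-c}$, however small $c>0$ is. The price is that one set must serve for all times in $[N,4N]$.

For nilflows, the points without shear move as time varies. Our main work is a Sard-type argument showing that a single small set contains an endpoint of every unsheared orbit segment of length in $[N,4N]$.

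## 2. A spectral criterion

In this section $S$ is an ergodic, volume-preserving diffeomorphism of a torus $X$, acting on the first coordinate by $x\mapsto x+\alpha$. The roof $f$ is smooth and positive.

For any function $g$, its Birkhoff sums $g_n$ are defined for $n\in\mathbb Z$ by $g_1=g$ and $g_{n+l}=g_n+g_l\circ S^n$. The special flow $T_t$ is vertical translation on $X\times\mathbb R$ modulo $(p,s)\sim(Sp,s-f(p))$.

The operator $U_\tau a=e(-\tau f)\,a\circ S$ is unitary on $L^2(X)$. Put
$$c_n(a,b;\tau)=\langle U_\tau^na,b\rangle=\int_Xe(-\tau f_n)\,(a\circ S^n)\,\bar b\,d\mu .$$
Then $c_{-n}(a,b;\tau)=\overline{c_n(b,a;\tau)}$.

Throughout, $N$ runs over large powers of $2$, and $I$ denotes a compact interval in $\mathbb R\setminus\{0\}$. Given smooth functions $\chi_N:X\to[0,1]$, set
$$\mathcal E_N(a,b)=N\sup\{|c_n(\chi_Na,\chi_Nb;\tau)|:\ N\le|n|\le4N,\ \tau\in I\}.$$
For $u\in C_c^\infty(0,1)$, $z\in\mathbb T$ and $0<\delta<1$, define the *thin observable*
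$$u_{z,\delta}(p)=\delta^{-1/2}u((x-z)/\delta),$$
supported where $x$ lies in the arc $(z,z+\delta)$.

**Proposition 1.** *Suppose the $\chi_N$ can be chosen so that the following hold for every $I$.*

- *(a) $\sum_N\|1-\chi_N\|_2<\infty$.*
- *(b) $\sum_N\mathcal E_N(a,b)<\infty$ for all smooth $a,b$.*
- *(c) There are powers of two $N_\nu\to\infty$ and numbers $\delta_\nu>0$ such that $\|n\alpha\|>\delta_\nu$ for $0<|n|<2N_\nu$ and, for all $u,v\in C_c^\infty(0,1)$,*
$$\sup_z\sum_{N\ge N_\nu}\mathcal E_N(u_{z,\delta_\nu},v_{z,\delta_\nu})\longrightarrow0\qquad(\nu\to\infty).$$

*Then the special flow has countable Lebesgue spectrum.*

*Proof.* **Spectral measures.** For smooth $a$ and $\psi\in C_c^\infty(\mathbb R)$, let
$$G_{a,\psi}(p,s)=\sum_{n\in\mathbb Z}a(S^np)\,\psi(s-f_n(p)).$$
This is a function on the flow space. Unfolding gives
$$\langle G,G_{a,\psi}\rangle=\int_{X\times\mathbb R}G(p,s)\,\overline{a(p)\psi(s)}\,d\mu\,ds,$$
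so these functions span a dense subspace of $L^2$. It also gives
$$\langle G_{a,\psi}\circ T_t,G_{b,\psi}\rangle=\sum_n\int_{\mathbb R}e(t\tau)|\hat\psi(\tau)|^2c_n(a,b;\tau)\,d\tau,\tag{3}$$
with finitely many nonzero terms for each $t$.

Consider the Fejér sums
$$\Phi_N(a,b)(\tau)=\sum_{|n|<N}\Big(1-\frac{|n|}N\Big)c_n(a,b;\tau)=\frac1N\Big\langle\sum_{n=0}^{N-1}U_\tau^na,\sum_{n=0}^{N-1}U_\tau^nb\Big\rangle .$$
They are nonnegative when $a=b$. By (3), Lévy's continuity theorem and polarization, the measures $|\hat\psi|^2\Phi_N(a,b)\,d\tau$ converge weakly to the spectral measure of the pair $(G_{a,\psi},G_{b,\psi})$. The same is therefore true with $\Phi_N$ replaced by
$$\Psi_N=2\Phi_{2N}-\Phi_N .$$

**An $L^1$ bound.** Choose $\psi$ with $|\hat\psi|\ge1$ on $I$ and with support of diameter less than $\min f$. Then $\int|\hat\psi|^2c_n\,d\tau=0$ for $n\neq0$. By positivity, $\int_I\Phi_N(a,a)\le\|\psi\|_2^2\|a\|_2^2$. The Cauchy–Schwarz inequality now gives, uniformly in $N$,
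$$\|\Phi_N(a,b)\|_{L^1(I)}\lesssim_I\|a\|_2\|b\|_2.\tag{4}$$

The coefficient of $c_n$ in $\Psi_{2N}-\Psi_N$ lies in $[0,1]$ and vanishes unless $N<|n|<4N$. Split $a=\chi_Na+(1-\chi_N)a$, and split $b$ likewise. Applying (4) to the terms containing $1-\chi_N$, we obtain
$$\|(\Psi_{2N}-\Psi_N)(a,b)\|_{L^1(I)}\lesssim_I\|(1-\chi_N)a\|_2\|b\|_2+\|a\|_2\|(1-\chi_N)b\|_2+\mathcal E_N(a,b).\tag{5}$$

By (a) and (b), $\Psi_N(a,b)$ converges in $L^1_{\rm loc}(\mathbb R\setminus\{0\})$ to a function $\Psi_\infty(a,b)$. Away from $0$, the spectral measure of $(G_{a,\psi},G_{b,\psi})$ thus has density $|\hat\psi|^2\Psi_\infty(a,b)$. By ergodicity, mean-zero functions have no spectral atom at $0$. So the spectrum on mean-zero functions is absolutely continuous.

**Multiplicity.** Write the mean-zero space as a direct integral $\int^\oplus\mathcal H_\tau\,d\tau$ diagonalizing the flow. Fix $I$ and $L\ge1$. Choose orthonormal functions $u^1,\dots,u^L\in C_c^\infty(0,1)$, and put $a^i=u^i_{z,\delta_\nu}$.

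For $0<|n|<2N_\nu$, the supports of $a^i\circ S^n$ and $a^j$ are disjoint. Hence $(\Psi_{N_\nu}(a^i,a^j))_{i,j}$ is the identity matrix. Moreover,
$$\int_{\mathbb T}\|(1-\chi_N)u^i_{z,\delta_\nu}\|_2^2\,dz=\|1-\chi_N\|_2^2 .$$
We can therefore choose $z=z_\nu$ so that
$$\sum_{i=1}^L\sum_{N\ge N_\nu}\|(1-\chi_N)a^i\|_2\le L\sum_{N\ge N_\nu}\|1-\chi_N\|_2 .$$

Sum (5) over $N\ge N_\nu$ and use (a) and (c). The matrix $(\Psi_\infty(a^i,a^j))_{i,j}$ tends to the identity in $L^1(I)$ as $\nu\to\infty$. It is thus invertible outside a subset of $I$ of arbitrarily small measure.

After multiplication by $|\hat\psi(\tau)|^2$, this is the Gram matrix of $L$ vectors in $\mathcal H_\tau$. Taking $\hat\psi$ nonvanishing on $I$, we get $\dim\mathcal H_\tau\ge L$ almost everywhere on $I$. Since $I$ and $L$ are arbitrary, the proof is complete. ∎

We check (b) and (c) by non-stationary phase.

**Lemma 2.** *Let $D=(D_1,\dots,D_r)$ be constant vector fields on $X$. Let $\varphi$ and $A$ be smooth, with $\varphi$ real. Suppose that on the support of $A$,*
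$$|D\varphi|\ge\lambda,\qquad|D^\gamma\varphi|\le C_\gamma\lambda R^{|\gamma|-1}\ \ (|\gamma|\ge2),\qquad|D^\gamma A|\le C_\gamma A_0R^{|\gamma|}\ \ (|\gamma|\ge0).$$
*Then for $\tau\in I$ and every integer $J\ge0$,*
$$\Big|\int e(-\tau\varphi)A\,d\mu\Big|\lesssim A_0(R/\lambda)^J,$$
*with a constant depending only on $I$, $J$, $r$ and the $C_\gamma$.*

*Proof.* Put $v_i=D_i\varphi/|D\varphi|^2$. The chain rule gives $|D^\gamma v_i|\lesssim\lambda^{-1}R^{|\gamma|}$ on the support of $A$. Now integrate by parts $J$ times, using $e(-\tau\varphi)=(-2\pi i\tau)^{-1}\sum_iv_iD_ie(-\tau\varphi)$. ∎

In both applications we take $\varphi=f_n$ and $A=((\chi_Na)\circ S^n)\,\chi_N\bar b$, for $N\le n\le4N$, with
$$R=N^{1/8},\qquad\lambda\gtrsim N^{2/5},\qquad A_0\lesssim N^2.\tag{6}$$
The lemma then gives $\mathcal E_N(a,b)\lesssim N^{-1}$. Negative $n$ are handled by exchanging $a$ and $b$.

## 3. Birkhoff sums over the skew shift

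In Sections 3–5, $S$ is the map (1), $\alpha\in\mathcal L$, and $Z=\partial_y$. We have
$$S^j(x,y)=\big(x+j\alpha,\ y+Ejx+E\alpha j(j-1)/2+j\beta\big).$$
Recall that $\|j\alpha\|>1/(2q_i)$ for $0<|j|<q_i$. Condition (2) implies, for every $\varepsilon>0$,
$$q_{i+1}\lesssim_\varepsilon q_i^{1+\varepsilon},\qquad\|j\alpha\|\gtrsim_\varepsilon|j|^{-1-\varepsilon}\quad(j\ne0).\tag{7}$$

Let $g^{[m]}=\sum_l\hat g(l,m)e(lx+my)$. Let $\mathcal C$ be the space of smooth complex functions with $g^{[0]}=0$, and put
$$\|g\|_*=\sum_{l,m}|m|^{1/2}|\hat g(l,m)|.$$
For a finite sequence $w$, let $\|w\|_{BV}=\sup|w_j|+\sum|w_{j+1}-w_j|$.

### 3.1. Upper bounds

We use the classical bound for quadratic Weyl sums without a logarithm [FJK, Theorem 6]. If $\gcd(a,r)=1$ and $|\xi-a/r|\le r^{-2}$, then, uniformly in $\xi'$,
$$\Big|\sum_{j=1}^Le(\xi j^2+\xi'j)\Big|\lesssim Lr^{-1/2}+r^{1/2}.$$

**Lemma 3.** *Let $g\in\mathcal C$ and let $J$ be an interval of integers. If $q$ is a denominator of $\alpha$ and $|J|\le q$, then*
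$$\Big|\sum_{j\in J}g\circ S^j\Big|\le C_0\|g\|_*\sqrt q,\tag{8}$$
*where $C_0$ depends only on $E$. For arbitrary $J$ and weights $w$,*
$$\Big|\sum_{j\in J}w_j\,g\circ S^j\Big|\lesssim_{g,\varepsilon}\|w\|_{BV}|J|^{1/2+\varepsilon}.\tag{9}$$

*Proof.* Along an orbit, the character $e(lx+my)$ has a quadratic phase with leading coefficient $\xi=Em\alpha/2$. By Dirichlet's theorem there is a reduced fraction $a/r$ with $r\le4q$ and $|\xi-a/r|\le1/(4qr)$. Then $\|Emr\alpha\|\le1/(2q)$, so $E|m|r\ge q$. The Weyl sum over $J$ is therefore $O(\sqrt{E|m|q})$. Summing over characters proves (8).

For (9), apply (8) with the least denominator $q\ge|J|$, and use (7) and summation by parts. ∎

### 3.2. Non-trivial roofs and the class $\mathcal Q$

The next lemma goes back to Katok [K2]; see also [AFU].

**Lemma 4.** *For smooth real $f$ and $m\ne0$, the limit $V(f^{[m]})=\lim_{n\to\infty} n^{-1}\|(f^{[m]})_n\|_2^2$ exists. If it vanishes for every $m\neq0$, then $f$ is trivial.*

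*Proof.* For $\omega=(l,m)$ with $m\ne0$ and $0\le l<E|m|$, put $e_\omega=e(lx+my)$. The function $e_\omega\circ S^j$ is a unimodular multiple of the character of frequency $(l+Emj,m)$. So there is an orthonormal expansion
$$f-f^{[0]}=\sum_{\omega,j}b_{\omega,j}\,e_\omega\circ S^j,$$
whose coefficients decay faster than any power of $|m|(1+|j|)$. By Fejér's theorem,
$$V(f^{[m]})=\sum_{l=0}^{E|m|-1}\Big|\sum_jb_{(l,m),j}\Big|^2.$$

If all these limits vanish, the numbers $u_{\omega,j}=\sum_{i>j}b_{\omega,i}=-\sum_{i\le j}b_{\omega,i}$ also decay rapidly. Then $u=\sum u_{\omega,j}\,e_\omega\circ S^j$ is smooth, and $u\circ S-u=f-f^{[0]}$. By (7), $f^{[0]}-\int f$ is a smooth coboundary over the rotation. ∎

Define $\mathcal Q$ as the set of smooth real $f$ such that, for every $m\ne0$ and every $k\ge1$,
$$f^{[m]}\ \text{ lies in the }\|\cdot\|_*\text{-closure of }\ \operatorname{span}_{\mathbb C}\{Z^jf:j\ge k\}.$$

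**Lemma 5.** *The set $\mathcal Q$ is a dense $G_\delta$. It contains all real-analytic functions and all smooth trigonometric polynomials in $y$.*

*Proof.* For the functions named, the weights $w_m=|m|^{1/2}\sum_l|\hat f(l,m)|$ decay exponentially. It suffices to show that the sequences $(m^j)_m$, $j\ge k$, span a dense subspace of $\ell^1(\mathbb Z,w)$.

Suppose a bounded sequence $(b_m)$ satisfies $\sum_mb_mw_mm^j=0$ for all $j\ge k$. The real-analytic function $\sum_mb_mw_me(mt)$ then has a finite Taylor series at $0$, so it is a polynomial. It is periodic with mean zero, so it vanishes. Density follows from the Hahn–Banach theorem.

Finally, for fixed $m$ and $k$, approximability with error less than $1/n$ is an open condition on $f$. ∎

### 3.3. A small-ball estimate

For $k\ge1$ define
$$H_n^k[g]=\sum_{j=0}^{n-1}(1-j/n)^k\,g\circ S^j .$$
The point of the next lemma is that $\zeta$ does not depend on $k$.

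**Lemma 6.** *Let $g^\circ=\varphi(x)e(my)$ be smooth, with $m\ne0$ and $V(g^\circ)>0$. There are $\zeta\in(0,1]$ and $\varepsilon_0>0$ with the following property. If $g\in\mathcal C$, $\|g-g^\circ\|_*<\varepsilon_0$, $k\ge1$ and $0<\theta\le1/10$, then for all large $N$ and all $N\le n\le4N$,*
$$\mu\{|H_n^k[g]|\le N^{1/2-\theta}\}\le N^{-\zeta\theta}.$$

*Proof.* **Step 1: every orbit has many large increments.** The function $|g^\circ_l|^2$ depends only on $x$. The iterates under $S$ of a character with $m\neq0$ are orthonormal. Expanding $g^\circ$ in characters therefore gives
$$\|g^\circ_l\|_2\lesssim l^{1/2},\qquad\|\partial_x(g^\circ_l)\|_2\lesssim l^{3/2}.$$
So $|g^\circ_l|^2$ has total variation at most $Cl^2$. By the Denjoy–Koksma inequality, for every denominator $q$, every $p$ and all large $l$,
$$\frac1q\sum_{j=0}^{q-1}|g^\circ_l(S^jp)|^2\ge\frac{V(g^\circ)\,l}2-\frac{Cl^2}q .$$
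Take $l=\lfloor c_1q\rfloor$, with $c_1\in(0,1)$ fixed and small. For large $q$ the right side is at least $9c^2q$, for some constant $c>0$.

Put $\varepsilon_0=c/C_0$. By (8), the root mean square of $|g_l(S^jp)|$ over $0\le j<q$ is at least $2c\sqrt q$. Also by (8),
$$|g_t|\le C_1\sqrt q\qquad(0\le t\le2q),\tag{10}$$
where $C_1=2C_0(\|g^\circ\|_*+\varepsilon_0)$. With $b=3c^2/C_1^2$, it follows that for every $p$,
$$\#\{0\le j<q:\ |g_l(S^jp)|\ge c\sqrt q\}\ge bq.\tag{11}$$
The constants $c$, $C_1$ and $b$ do not depend on $g$, $k$ or $\theta$.

**Step 2: a gain at each denominator.** Write $H=H^k_n[g]$. Let $w(s)$ equal $1$ for $s\le0$, $(1-s)^k$ on $[0,1]$, and $0$ for $s\ge1$. For $0\le t\le N$,
$$H-H\circ S^t-g_t=\sum_{j\ge0}\Big(w\big(\tfrac jn\big)-w\big(\tfrac{j-t}n\big)\Big)g\circ S^j .$$
Since $w$ is Lipschitz and $w'$ has bounded variation, these weights have $BV$ norm $O_k(t/N)$. By (9), the sum is $O(tN^{-1/2+\varepsilon})$. Thus, uniformly for denominators $q\in[N^{1-3\theta/2},N^{1-\theta}]$ and $0\le t\le2q$,
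$$H-H\circ S^t=g_t+o(\sqrt q).\tag{12}$$

Let $Y(v)=\{|H|\le v\}$, $c'=c/3$ and $C'=C_1+c$. Suppose $p\in Y(c'\sqrt q)$. By (10) and (12), $S^tp\in Y(C'\sqrt q)$ for all $0\le t<2q$. For each $j$ counted in (11), formula (12) shows that one of $S^jp$ and $S^{j+l}p$ lies outside $Y(c'\sqrt q)$.

So at least $bq/2$ values $t\in[0,2q)$ satisfy $S^tp\in Y(C'\sqrt q)\setminus Y(c'\sqrt q)$. Integrating over $p$ and using the invariance of $\mu$, we get
$$\mu(Y(C'\sqrt q))\ge(1+b/4)\,\mu(Y(c'\sqrt q)).\tag{13}$$

**Step 3: iteration.** Since $q_{i+2}\ge2q_i$, there is an integer $L$, depending only on $C'/c'$, with $c'\sqrt{q_{i+L}}\ge C'\sqrt{q_i}$ for all $i$. Apply (13) to every $L$-th denominator in $[N^{1-3\theta/2},N^{1-\theta}]$. By (2) there are at least $c_\alpha\theta\log N/(2L)$ of these. For large $N$, each satisfies $c'\sqrt q\ge N^{1/2-\theta}$. Hence
$$\mu(Y(N^{1/2-\theta}))\le(1+b/4)^{-c_\alpha\theta\log N/(2L)}.$$
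Take $\zeta=\min\{1,\ c_\alpha\log(1+b/4)/(2L)\}$. ∎

## 4. Removing the segments without shear

Fix a smooth real $f$. A *segment* is a pair $(p,n)$ with $p\in\mathbb T^2$ and $N\le n\le4N$. Its *endpoints* are $p$ and $S^np$. For a polynomial $w(s)$ and $g\in\mathcal C$, define the moment
$$M(w,g;p,n)=N^{-1/2}\sum_{j=0}^{n-1}w(j/N)\,g(S^jp).$$

We differentiate in $p$ with the vector fields $D_1=(EN)^{-1}\partial_x$ and $D_2=\partial_y$. They satisfy
$$D_1(g\circ S^j)=\big(D_1g+\tfrac jND_2g\big)\circ S^j,\qquad D_2(g\circ S^j)=(D_2g)\circ S^j.\tag{14}$$
For $w$ of bounded degree with bounded coefficients, (9) and (14) give
$$|D^\gamma M(w,g)|\lesssim N^\varepsilon\quad(|\gamma|\ge0),\tag{15}$$
$$D_1M(w,g)=M(sw,Zg)+O(N^{-1/2}),\qquad D_2M(w,g)=M(w,Zg).\tag{16}$$

Call a segment *$(k,\kappa)$-flat* if
$$|M(s^i,Z^kf;p,n)|\le N^{-\kappa}\qquad\text{for }0\le i\le k .$$

**Lemma 7.** *Let $k\ge1$ and $0<\kappa\le1/10$. For large $N$ there is a set $B\subset\mathbb T^2$ with $\mu(B)\le N^{-\kappa/10}$ such that every $(k,\kappa)$-flat segment with both endpoints outside $B$ is $(k+1,\kappa/20)$-flat.*

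*Proof.* We begin with an elementary estimate. Let $h$ be real and smooth, with $|D_\ell^2h|\le\Lambda$ for some $\ell\in\{1,2\}$, and let $0<\eta\le\Lambda$. Then
$$\mu\{|h|\le r,\ |D_\ell h|\ge\eta\}\lesssim r\Lambda/\eta^2.\tag{17}$$
Indeed, each orbit of $D_\ell$ is a circle of period at least $1$. Cut it into arcs of time-length between $\eta/(4\Lambda)$ and $\eta/(2\Lambda)$. On an arc meeting the set in (17) we have $|D_\ell h|\ge\eta/2$ throughout. So the set occupies length at most $4r/\eta$ in that arc, which proves (17).

Put $g=Z^kf$ and
$$\varepsilon=\kappa/200,\qquad\rho=N^{-2\kappa/3},\qquad\eta=N^{-\kappa/10},\qquad r=N^{-\kappa+2\varepsilon}.$$
Choose a set $\mathcal N$ of $O(1/\rho)$ integers in $[N,4N]$ such that every integer of this interval is within $\rho N$ of $\mathcal N$. For $n_0\in\mathcal N$ and $0\le i<k$, define the real functions
$$h_{n_0,i}(p)=M\big((\tfrac{n_0}N-s)s^i,g;p,n_0\big),\qquad\tilde h_{n_0}(p)=N^{-1/2}\sum_{j=1}^{n_0}\frac{n_0-j}N\,g(S^{-j}p).$$
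By (9) and (14), their second derivatives in $D_1,D_2$ are $O(N^\varepsilon)$.

Let $B$ be the union of the sets in (17), over all these functions and $\ell=1,2$. Then
$$\mu(B)\lesssim\rho^{-1}rN^\varepsilon\eta^{-2}=N^{-2\kappa/15+3\varepsilon}.$$
So $\mu(B)\le N^{-\kappa/10}$ for large $N$.

Now let $(p,n)$ be $(k,\kappa)$-flat with both endpoints outside $B$. Choose $n_0\in\mathcal N$ with $|n-n_0|\le\rho N$.

*The first endpoint.* For $j$ between $n$ and $n_0$, the weights $(n_0/N-j/N)(j/N)^i$ have $BV$ norm $O(\rho)$. By (9),
$$h_{n_0,i}(p)=M\big((\tfrac{n_0}N-s)s^i,g;p,n\big)+O(\rho^{3/2}N^\varepsilon).$$
The polynomial here has degree at most $k$. Flatness therefore gives $|h_{n_0,i}(p)|\lesssim N^{-\kappa+\varepsilon}$, and so $|h_{n_0,i}(p)|\le r$.

Since $p\notin B$, both $|D_1h_{n_0,i}(p)|$ and $|D_2h_{n_0,i}(p)|$ are less than $\eta$. Express these derivatives by (16), and replace $n_0$ by $n$ at a cost of $O(\rho N^\varepsilon)$. We obtain
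$$\big|M\big((\tfrac nN-s)s^i,Zg;p,n\big)\big|\lesssim\eta\qquad(0\le i\le k).\tag{18}$$

*The second endpoint.* In the same way,
$$\tilde h_{n_0}(S^np)=M\big(s-\tfrac{n-n_0}N,g;p,n\big)+O(\rho^{3/2}N^\varepsilon)$$
has modulus at most $r$. Since $S^np\notin B$, we get $|D_2\tilde h_{n_0}(S^np)|<\eta$. This derivative equals $M(s,Zg;p,n)+O(\rho N^\varepsilon)$, so
$$|M(s,Zg;p,n)|\lesssim\eta.\tag{19}$$

Because $1\le n/N\le4$, every monomial of degree at most $k+1$ is a combination, with bounded coefficients, of the polynomials in (18) and (19). All the required moments of $Zg=Z^{k+1}f$ are thus $O(\eta)$, hence at most $N^{-\kappa/20}$ for large $N$. ∎

**Proposition 8.** *Let $f\in\mathcal Q$ be non-trivial. There are sets $B_N$ with $\sum_N\mu(B_N)^{1/2}<\infty$ such that every $(1,1/10)$-flat segment has an endpoint in $B_N$. The same holds for $f=\tilde f+t\cos2\pi y$, for every smooth real $\tilde f$ and almost every $t$.*

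*Proof.* Let $k\ge1$, and let $P(\xi)$ be a complex polynomial of degree $K$ divisible by $\xi^k$. Both are chosen below, independently of $N$. Put $g=P(Z)f$ and $\kappa=20^{1-K}/10$.

Applying Lemma 7 repeatedly gives a set $B_N'$ of measure $O(N^{-\kappa/10})$ with the following property. Every $(1,1/10)$-flat segment $(p,n)$ with both endpoints outside $B_N'$ is $(j,\kappa)$-flat for all $1\le j\le K$. Only the derivatives $Z^jf$ with $k\le j\le K$ occur in $g$. So such a segment satisfies
$$|M(s^i,g;p,n)|\lesssim N^{-\kappa}\qquad(0\le i\le k).\tag{20}$$

Put $\rho=N^{-\kappa/k}$, and choose a set $\mathcal N$ of $O(1/\rho)$ integers as in the previous proof. Take $n_0\in\mathcal N$ with $|n-n_0|\le\rho N$. For $j$ between $n$ and $n_0$, the weights $(1-j/n_0)^k$ have $BV$ norm $O(\rho^k)$. By (20) and (9),
$$|H^k_{n_0}[g](p)|\lesssim N^{1/2-\kappa}+\rho^kN^{1/2+\varepsilon}\lesssim N^{1/2-\kappa+\varepsilon}.$$
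For large $N$, the point $p$ therefore belongs to
$$B_N''=\bigcup_{n_0\in\mathcal N}\big\{|H^k_{n_0}[g]|\le N^{1/2-\kappa/2}\big\}.$$
We take $B_N=B_N'\cup B_N''$. It remains to choose $k$ and $P$ so that $\sum_N\mu(B_N'')^{1/2}<\infty$.

*Non-trivial $f\in\mathcal Q$.* By Lemma 4, some $g^\circ=f^{[m]}$ with $m\neq0$ has $V(g^\circ)>0$. Take $\zeta$ and $\varepsilon_0$ from Lemma 6, and then fix $k>4/\zeta$. By the definition of $\mathcal Q$, we can choose $P$ with $\|P(Z)f-g^\circ\|_*<\varepsilon_0$. Lemma 6 gives
$$\mu(B_N'')\lesssim N^{\kappa/k-\zeta\kappa/2}.$$
The exponent is negative, so the sum over powers of two converges.

*The family $f=\tilde f+t\cos2\pi y$.* Take $\zeta$ from Lemma 6 for $g^\circ=e(y)$, which has $V(g^\circ)=1$. Fix $k>4/\zeta$ and put
$$P(\xi)=\Big(\frac{\xi}{2\pi i}\Big)^k\Big(1+\frac\xi{2\pi i}\Big).$$
Then $P(Z)\cos2\pi y=g^\circ$, so
$$H^k_{n_0}[g]=H^k_{n_0}[P(Z)\tilde f]+t\,H^k_{n_0}[g^\circ].$$
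By Lemma 6, $|H^k_{n_0}[g^\circ](p)|>N^{1/2-\kappa/4}$ outside a set of measure at most $N^{-\zeta\kappa/4}$. For $p$ outside that set, the values of $t$ with $|H^k_{n_0}[g](p)|\le N^{1/2-\kappa/2}$ have measure at most $2N^{-\kappa/4}$. Hence, for every $T>0$,
$$\int_{-T}^T\mu(B_N'')\,dt\lesssim_TN^{\kappa/k-\zeta\kappa/4}.$$
The exponent is again negative. By Cauchy–Schwarz, $\sum_N\mu(B_N'')^{1/2}$ is locally integrable in $t$, and so finite for almost every $t$. ∎

## 5. Proof of Theorem A

Lemma 5 gives the stated properties of $\mathcal Q$. Let $f$ be a positive roof for which Proposition 8 provides sets $B_N$. We verify the hypotheses of Proposition 1, with $R=N^{1/8}$ and $D=(D_1,D_2)$.

For $N\le n\le4N$, formulas (9) and (14) give
$$D_1f_n=\sqrt N\,M(s,Zf)+O(1),\qquad D_2f_n=\sqrt N\,M(1,Zf),\tag{21}$$
$$|D^\gamma f_n|\lesssim N^{1/2+\varepsilon}\qquad(|\gamma|\ge1).\tag{22}$$
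Here the part $f^{[0]}$ contributes only $O(1)$. Fix $\varepsilon=1/100$.

**The cutoff.** Define the box
$$\Omega=\{(u/(EN),v):\ |u|,|v|\le1/R\}.$$
Then $S^n(p+\Omega)\subset S^np+5\Omega$. Choose a smooth function $\Xi$ with $1_{5\Omega}\le\Xi\le1_{6\Omega}$ and $|D^\gamma\Xi|\lesssim R^{|\gamma|}$. Fix a smooth $\omega:\mathbb R\to[0,1]$ with $\omega(0)=1$ and $\omega=0$ on $[1/2,\infty)$. Put
$$h=\mu(\Omega)^{-1}\,\Xi*1_{B_N},\qquad\chi_N=\omega(h).$$
Then $|D^\gamma\chi_N|\lesssim R^{|\gamma|}$, and
$$\|1-\chi_N\|_2^2\lesssim\int h\,d\mu\le36\,\mu(B_N).$$
So (a) holds.

**Shear on the support.** Suppose $|Df_n(p)|\le N^{2/5}/4$. By (22), $Df_n$ varies by $O(N^{3/8+\varepsilon})=o(N^{2/5})$ on $p+\Omega$. By (21), every segment $(p',n)$ with $p'\in p+\Omega$ is then $(1,1/10)$-flat.

Each such $p'$ therefore satisfies $p'\in B_N$ or $S^np'\in B_N$. Since $S^n$ preserves $\mu$, it follows that $h(p)+h(S^np)\ge1$, and hence $\chi_N(p)\chi_N(S^np)=0$. We conclude that
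$$|Df_n|\ge\lambda:=N^{2/5}/4\quad\text{on the support of }\chi_N\cdot(\chi_N\circ S^n).$$
Since $1/2+\varepsilon<2/5+1/8$, (22) also gives $|D^\gamma f_n|\lesssim\lambda R^{|\gamma|-1}$ for $|\gamma|\ge2$.

**Conditions (b) and (c).** By (14), composition with $S^n$ changes bounds on $D$-derivatives only by constant factors. For fixed smooth $a,b$, Lemma 2 thus applies with the parameters (6). This proves (b).

For (c), take $N_\nu=2^\nu$ and $\delta_\nu=N_\nu^{-9/8}$. By (7), for large $\nu$ we have $\|n\alpha\|>\delta_\nu$ whenever $0<|n|<2N_\nu$. If $N\ge N_\nu$, then $(N\delta_\nu)^{-1}\le R$, so
$$|D^\gamma u_{z,\delta_\nu}|\lesssim\delta_\nu^{-1/2}R^{|\gamma|}.$$
Lemma 2 applies with $A_0=\delta_\nu^{-1}\le N^{9/8}$, uniformly in $z$ and $\nu$. The sum in (c) is therefore $O(1/N_\nu)$.

Proposition 1 completes the proof. ∎

## 6. Proof of Theorem B

**The flows.** We use Fayad's construction [F1], which is based on frequencies introduced by Yoccoz. Choose $\alpha,\alpha'\in(0,1)$ and positive integers $r_i$ such that:

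- $r_1,r_3,\dots$ are successive denominators of $\alpha$;
- $r_2,r_4,\dots$ are successive denominators of $\alpha'$;
- $r_{i+1}\ge e^{3r_i}$ for all $i$.

This is achieved by choosing large partial quotients alternately.

The numbers $1,\alpha,\alpha'$ are rationally independent. Otherwise $k\alpha+k'\alpha'\in\mathbb Z$ for some nonzero integers $k,k'$. For large odd $i$ this would give
$$\frac1{2r_{i+1}}<\|k'r_i\alpha'\|=\|kr_i\alpha\|\le\frac{|k|}{r_{i+2}},$$
which is false.

Extend $(\alpha,\alpha')$ to a vector $\boldsymbol\alpha$ defining a minimal translation $S$ of $X=\mathbb T^{d-1}$. Call the first two coordinates $x,y$. Write $(x_i,\alpha_i)=(x,\alpha)$ for odd $i$, and $(x_i,\alpha_i)=(y,\alpha')$ for even $i$. The roof is
$$f=1+\sum_{i\ge1}e^{-r_i}\cos2\pi r_ix_i .$$

To realize it as a time change, let $p_i$ be the integer nearest to $r_i\alpha_i$. Put $w_i=\big(\int_0^1e(t(r_i\alpha_i-p_i))\,dt\big)^{-1}$, so that $|w_i|\le\pi/2$. The function
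$$F(p,s)=1+\operatorname{Re}\sum_ie^{-r_i}w_i\,e(r_ix_i-p_is)$$
is real analytic and positive on $X\times\mathbb T=\mathbb T^d$. The vector field $(\boldsymbol\alpha,1)/F$ returns to $\{s=0\}$ with return map $S$ and return time $f$. So it suffices to verify Proposition 1 for this special flow.

**Shear.** Say that $N$ is in *stage $i$* if $e^{2r_i}\le N<e^{2r_{i+1}}$. In that case
$$r_i\le\log N,\qquad e^{-r_i}\ge N^{-1/2},\qquad r_{i+2}>N^{3/2}.$$
We use the single vector field $D=\partial/\partial x_i$. Let $N\le n\le4N$ and $k\ge1$. As in [F1], we estimate the contribution of the $j$-th term of $f$ to $D^kf_n$.

- Terms with $j\not\equiv i\pmod2$ contribute nothing.
- For $j<i$ of the same parity, the geometric sum is at most $1/(2\|r_j\alpha_j\|)\le r_{j+2}\le r_i$. These terms contribute $O_k(\log N)$ in total.
- For $j>i$ of the same parity, $r_j>N^{3/2}$. These terms contribute $O_k(N\sum_jr_j^ke^{-r_j})=O_k(1)$.
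- The term $j=i$ contributes $O_k(r_i^ke^{-r_i}N)$.

Since $n\|r_i\alpha_i\|\le n/r_{i+2}\le4N^{-1/2}$, for $k=1$ we get more precisely
$$Df_n=-2\pi r_ie^{-r_i}n\big(\sin2\pi r_ix_i+O(N^{-1/2})\big)+O(\log N).$$

**The cutoff.** Fix a smooth $\omega:\mathbb R\to[0,1]$ that vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$. Put
$$\chi_N=\omega\big(N^{1/10}\sin2\pi r_ix_i\big),\qquad\lambda=r_ie^{-r_i}N^{9/10}\ge N^{2/5},\qquad R=N^{1/8}.$$
Then $\|1-\chi_N\|_2^2\lesssim N^{-1/10}$, so (a) holds.

For large $N$, the estimates above give $|Df_n|\ge\lambda$ on the support of $\chi_N$. They also give
$$|D^kf_n|\lesssim\lambda R^{k-1}\quad(k\ge2),\qquad|D^k\chi_N|\lesssim R^k\quad(k\ge0).$$
Since $D$ commutes with $S$, Lemma 2 applies with the parameters (6). This proves (b).

**Thin observables.** Let $\nu$ run over large odd integers. Put $\delta_\nu=1/(2r_\nu)$, and let $N_\nu$ be the power of two in $(r_\nu/4,r_\nu/2]$. Then $\|n\alpha\|>\delta_\nu$ for $0<|n|<2N_\nu$.

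Every $N\ge N_\nu$ is in a stage $i\ge\nu-1$, because $r_\nu/4\ge e^{2r_{\nu-1}}$. If $i=\nu-1$, then $D=\partial_y$ annihilates $u_{z,\delta_\nu}$. If $i\ge\nu$, then $1/\delta_\nu\le\log N\lesssim R$. In both cases
$$|D^ku_{z,\delta_\nu}|\lesssim\delta_\nu^{-1/2}R^k.$$
Lemma 2 applies with $A_0=1/\delta_\nu\le8N$, uniformly in $z$ and $\nu$. The sum in (c) is therefore $O(1/N_\nu)$.

Proposition 1 completes the proof. ∎

## References

- **[AFK]** F. Abdedou, B. Fayad, A. Kessi, *Analytic reparametrizations of translation toral flows with countable Lebesgue spectrum*, arXiv:2208.10571.
- **[AFRU]** A. Avila, G. Forni, D. Ravotti, C. Ulcigrai, *Mixing for smooth time-changes of general nilflows*, arXiv:1905.11628.
- **[AFU]** A. Avila, G. Forni, C. Ulcigrai, *Mixing for time-changes of Heisenberg nilflows*, J. Differential Geom. 89 (2011); arXiv:1003.4636.
- **[F1]** B. Fayad, *Analytic mixing reparametrizations of irrational flows*, Ergodic Theory Dynam. Systems 22 (2002), 437–468.
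- **[F2]** B. Fayad, *Smooth mixing flows with purely singular spectra*, Duke Math. J. 132 (2006); arXiv:math/0412172.
- **[FFK]** B. Fayad, G. Forni, A. Kanigowski, *Lebesgue spectrum of countable multiplicity for conservative flows on the torus*, arXiv:1609.03757.
- **[FJK]** H. Fiedler, W. Jurkat, O. Körner, *Asymptotic expansions of finite theta series*, Acta Arith. 32 (1977), 129–146.
- **[FK1]** G. Forni, A. Kanigowski, *Time-changes of Heisenberg nilflows*, arXiv:1711.05543.
- **[FK2]** G. Forni, A. Kanigowski, *Multiple mixing and disjointness for time changes of bounded-type Heisenberg nilflows*, J. Éc. polytech. Math. 7 (2020), 63–91.
- **[FU]** G. Forni, C. Ulcigrai, *Time-changes of horocycle flows*, J. Mod. Dyn. 6 (2012), 251–273.
- **[K1]** A. Katok, *Spectral properties of dynamical systems with an integral invariant on the torus*, Funct. Anal. Appl. 1 (1967).
- **[K2]** A. Katok, *Combinatorial Constructions in Ergodic Theory and Dynamics*, University Lecture Series 30, Amer. Math. Soc., 2003.
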